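\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\grad}{grad}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\epsilon\varepsilon
\newcommand\ii{\mathbf i}
\newcommand\bX{\mathbf X}
\newcommand\bY{\mathbf Y}
\newcommand\bZ{\mathbf Z}
\newcommand\bD{\mathbf D}
\newcommand\cK{\mathcal K}
\newcommand\cH{\mathcal H}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cU{\mathcal U}
\newcommand\N{\mathbb N}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\DD{\mathbb D}

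\begin{document}

\title{Stochastic stability of the resonances of Axiom A flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the eigenvalues of a smooth Axiom A flow without cycles, perturbed by small noise, converge with their multiplicities to the Pollicott--Ruelle resonances of the basic sets. No transversality is assumed, and the noise only has to satisfy H\"ormander's bracket condition. We also obtain complete asymptotic expansions, treat Dirichlet problems for elliptic noise, and show that the convergence can fail if there is a cycle. The proof carries the non-selfadjoint Witten--Helffer--Sj\"ostrand theory of Burghelea and Haller over from critical points to hyperbolic sets.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{S:intro}

Let $X$ be a vector field with flow $\varphi_t$ on a closed manifold $M$, and let $E$ be a complex vector bundle over $M$. All data are smooth. By a \emph{lift} of a real vector field $Y$ we mean a differential operator $\bY$ on the sections of $E$ such that $\bY(av)=(Ya)v+a\bY v$ for all functions $a$. Choose lifts $\bX,\bY_1,\dotsc,\bY_k$ of $X$ and of further vector fields $Y_1,\dotsc,Y_k$, as well as an endomorphism $\bZ$ of $E$, and put
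\begin{equation}\label{E:P}
P_\epsilon:=\bX+\epsilon\Delta,\qquad\Delta:=-\sum_{i=1}^k\bY_i^2+\bZ,\qquad0<\epsilon\leq1.
\end{equation}
We assume H\"ormander's condition:
\begin{itemize}
\item[(H)] The fields $X,Y_1,\dotsc,Y_k$ and their iterated brackets span $TM$.
\end{itemize}
Then $P_\epsilon$ has discrete spectrum in $L^2$.

On functions, $-X+\epsilon\sum Y_i^2$ generates the diffusion $dx=-X\,dt+\sqrt{2\epsilon}\sum Y_i\circ dw_i$. Every operator $\Delta$ of Laplace type can be written as in \eqref{E:P}.\footnote{Write the dual metric as $\sum Y_i\otimes Y_i$ and absorb the first order terms in the choice of the lifts.} In particular $\bX$ may be the Lie derivative $\mathcal L_X$ on forms and $\Delta$ the Hodge Laplacian. If moreover $X=\grad f$, then $\epsilon^{-1}P_\epsilon$ is conjugate to Witten's Laplacian \cite{W82} with parameter $1/2\epsilon$. For general $X$ there is no such selfadjoint form.

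We consider Axiom A flows without cycles. What we use of this hypothesis is the following.
\begin{itemize}
\item[(A)] There are finitely many disjoint compact invariant sets $K_j$, each of them a hyperbolic zero or a hyperbolic set without zeros, and a smooth function $F$ which is constant on each $K_j$ and satisfies $XF<0$ outside $\cK:=\bigcup K_j$.
\end{itemize}
Indeed, the chain recurrent set of such a flow is the union of its basic sets $K_j$, see \cite{FS77}, and $F$ is provided by the smooth version of Conley's theorem \cite{FKLZ04}. Examples are Anosov flows, Morse--Smale flows, and more generally all Axiom A flows satisfying the strong transversality condition.

For $\Re\lambda\ll0$ the operator $(\bX-\lambda)^{-1}=\int_0^\infty e^{t\lambda}e^{-t\bX}dt$ is bounded on $L^2$. The following is due to Dyatlov and Guillarmou \cite{DG16,DG18}.\footnote{The formulation given here is recovered in Section~\ref{S:model}, so our main theorem does not depend on these papers.}

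\begin{theorem}\label{T:DG}
Assume (A). Let $\chi$ be equal to $1$ near $K_j$ and have sufficiently small support. Then $\chi(\bX-\lambda)^{-1}\chi$ continues meromorphically to $\C$ as an operator from smooth sections to distributions. Its residue at $\lambda$ has finite rank $m_j(\lambda)$, which is independent of $\chi$.
\end{theorem}

The points with $m_j(\lambda)>0$ are the \emph{Pollicott--Ruelle resonances} of $K_j$, and $m_j(\lambda)$ is their multiplicity.

\begin{remark}\label{R:orbits}
If $K_j$ is a basic set without zeros, its resonances are the poles of the meromorphic continuation of
\begin{equation}\label{E:orbits}
\sum_\gamma\frac{T^\sharp_\gamma\,e^{\lambda T_\gamma}\tr\alpha_\gamma}{|\det(1-\mathcal P_\gamma)|},
\end{equation}
see \cite[Theorem~4]{DG16} and \cite{DG18}. Here $\gamma$ runs through the closed orbits in $K_j$, with period $T_\gamma$ and primitive period $T_\gamma^\sharp$. The map $\mathcal P_\gamma$ is the transverse differential of $\varphi_{-T_\gamma}$, and $\alpha_\gamma$ is induced by $e^{-T_\gamma\bX}$ on a fiber of $E$ over $\gamma$.
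\end{remark}

The problem of stochastic stability asks whether these numbers are what one observes in the presence of weak noise.

\begin{problem}\label{Q}
Do the eigenvalues of $P_\epsilon$ converge to the resonances as $\epsilon\to0$?
\end{problem}

The answer is known to be positive in several cases. Dyatlov and Zworski \cite{DZ15} treat Anosov flows with elliptic noise; for Anosov maps see \cite{BKL02}. Drouot \cite{D17} treats one degenerate noise, the kinetic Brownian motion in negative curvature. For gradient flows the limit of the spectrum is given by the harmonic approximation \cite{HS84,HS85}, and Dang and Rivi\`ere \cite{DR21} proved convergence to resonances and resonant states under Smale's transversality condition. The harmonic approximation extends to operators of Kramers--Fokker--Planck type with finitely many critical points \cite{HSS05}. For general basic sets Kifer \cite{K90} found the limit of the principal eigenvalue of scalar elliptic operators, and Gaspard \cite{G02} computed higher eigenvalues formally near equilibria and periodic orbits. Resonances of strongly transverse Axiom A flows can be realized on global anisotropic Sobolev spaces \cite{DR20,M21}. To our knowledge Problem~\ref{Q} has remained open for Axiom A flows, and for general noise satisfying (H) even in the Anosov case.

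We solve it under (A) and (H), and allow absorption at a boundary too. Call an open set $\Omega\subseteq M$ \emph{admissible} if $\Omega=M$, or if $\Delta$ is elliptic and each $K_j$ either lies in $\Omega$ or is disjoint from $\bar\Omega$. Let $P_{\epsilon,\Omega}$ be the Dirichlet realization of $P_\epsilon$, defined for $\Omega\neq M$ by its form on $H_0^1(\Omega)$. Nothing is assumed about the regularity of $\partial\Omega$ or the way $X$ meets it.

\begin{theorem}\label{T:main}
Assume (A) and (H), let $\Omega$ be admissible, and put $m(\lambda):=\sum_{K_j\subseteq\Omega}m_j(\lambda)$. Let $D\subseteq\C$ be an open disc such that $m$ vanishes on $\partial D$.
\begin{enumerate}
\item[(i)] For small $\epsilon$ the operator $P_{\epsilon,\Omega}$ has no eigenvalue on $\partial D$, and exactly $\sum_{\lambda\in D}m(\lambda)$ eigenvalues in $D$, counted with algebraic multiplicity.
\item[(ii)] Let $\Pi_\epsilon$ be the corresponding spectral projection. For every polynomial $g$ and every $a\in C^\infty(M)$ the trace $\tr(a\,g(P_{\epsilon,\Omega})\Pi_\epsilon)$ has a complete asymptotic expansion in non-negative integral powers of $\epsilon$.
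\item[(iii)] If a second admissible set $\Omega'$ contains the same sets $K_j$, then the eigenvalues of $P_{\epsilon,\Omega}$ and $P_{\epsilon,\Omega'}$ in $D$ can be matched up to $O(e^{-c/\epsilon})$, for some $c>0$.
\end{enumerate}
\end{theorem}

By (ii), an eigenvalue tending to a point with $m(\lambda)=1$ has a complete expansion. By (iii), for elliptic noise the spectrum is exponentially close to the union of the Dirichlet spectra of arbitrarily small neighborhoods of the basic sets, as for multiple wells in \cite{HS84}. The theorem concerns bounded sets of $\lambda$ only. It is false for Axiom A flows with cycles, see Proposition~\ref{P:cycle}.

Here are two consequences for $P_\epsilon=\mathcal L_X+\epsilon\Delta$, with $\Delta$ the Hodge Laplacian of any Riemannian metric. Under transversality, inequalities as in the first one were obtained in \cite{DR20,M21}.

\begin{corollary}\label{C:morse}
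Assume (A), and let $\mu_q$ be the total multiplicity of the resonance $0$ on $q$-forms with values in a flat bundle. Then exactly $\mu_q$ eigenvalues of $P_\epsilon$ in degree $q$ tend to $0$. Their generalized eigenspaces form a complex which computes the twisted cohomology. Hence the twisted Betti numbers satisfy $\sum_{q\leq l}(-1)^{l-q}(\mu_q-b_q)\geq0$ for all $l$.
\end{corollary}

\begin{corollary}\label{C:dynamo}
Suppose an Axiom A flow without cycles on a closed oriented $3$-manifold has a basic set with orientable stable bundle and topological entropy $h>0$. Then the induction equation $\partial_tB+\mathcal L_XB+\epsilon\Delta B=0$ has solutions $e^{-\lambda_\epsilon t}B_\epsilon$, where $B_\epsilon\neq0$ is an exact $2$-form and $\lambda_\epsilon\to-h$.
\end{corollary}

Such a flow is thus a steady fast dynamo. It need not preserve a volume, and we make no claim about the incompressible fast dynamo problem \cite{AK98}.

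Our starting point is the method of Burghelea and Haller \cite[Section~2]{BH10}. They observed that Witten's deformation localizes the spectrum without any use of selfadjointness. A lower bound for the real part of the operator, off a finite dimensional subspace, gives resolvent estimates with polynomial losses, and Riesz projections take the place of the min-max principle. In their setting the operator is a selfadjoint harmonic oscillator near each critical point. Near a basic set no comparable model exists. The lower bound holds only in an anisotropic norm, and without transversality the norms belonging to different basic sets need not fit together.

In Section~\ref{S:whs} we show that they do not have to. Witten's deformation by a Lyapunov function makes the interaction between the basic sets triangular, up to exponentially small errors, for $\Re\lambda\ll0$. The three circles theorem carries these errors to all other $\lambda$, provided that the local resolvents are bounded in $L^2$ by some power of $\epsilon$. In Section~\ref{S:model} we prove this bound, compute the local contributions and deduce the results above. The appendix contains the example with a cycle. Other techniques that we borrow are the escape functions of \cite{FRS08,FS11}, the absorbing operators of \cite{DV12,DG16}, and the compact modification of the generator in \cite{DZ15}. The maximum principle is applied to resolvents in a related way in \cite{TZ98}.

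\section{Witten deformation and localization of the spectrum}\label{S:whs}

We assume (A) and (H), although hyperbolicity is not needed in this section. A \emph{Lyapunov function} is any function with the properties of $F$ in (A). If $b$ is constant near each $K_j$, then $F+\sigma b$ is a Lyapunov function for small $|\sigma|$. We may therefore assume that the values $c_j:=F(K_j)$ are distinct. Fix $\delta>0$ so that $|c_i-c_j|>4\delta$ for $i\neq j$. A \emph{cut-off for $K_j$} is a smooth real function which equals $1$ near $K_j$ and has support in $\{|F-c_j|<\delta\}$.

Choose a Riemannian metric, and a Hermitian structure and a connection on $E$. Put $\Lambda:=(1+\nabla^*\nabla)^{1/2}$ and $\|v\|_s:=\|\Lambda^sv\|$, where $\|\cdot\|$ is the $L^2$-norm. Let $\bD_0,\bD_1,\dotsc,\bD_k$ be the skew-adjoint parts of $\bX,\bY_1,\dotsc,\bY_k$. They differ from these operators by selfadjoint endomorphisms of $E$. Unless indicated otherwise, sums over $i$ run from $1$ to $k$.

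H\"ormander's estimate \cite[(3.4) and Section~5]{H67}, applied in local trivializations, gives $0<\tau\leq1/4$ and $C$ such that
\begin{equation}\label{E:hor}
\|v\|_{2\tau}\leq C\Bigl(\|v\|+\|w_0\|+\sum\bigl(\|\bD_iv\|+\|w_i\|\bigr)\Bigr)
\end{equation}
for all smooth sections with $\bD_0v=w_0+\sum\bD_iw_i$.

Choose smooth real functions $\omega_j^\pm$ which vanish where $\pm(F-c_j)\leq\delta$ and are positive where $\pm(F-c_j)\geq2\delta$. The \emph{model operator} of $K_j$ is the following operator on $M$:
\begin{equation}\label{E:model}
Q_{j,\epsilon}:=P_\epsilon+W_j,\qquad W_j:=\omega_j^+\Lambda^\tau\omega_j^++\omega_j^-\Lambda^\tau\omega_j^-.
\end{equation}
We abbreviate
$$
R:=(P_{\epsilon,\Omega}-\lambda)^{-1},\qquad R_M:=(P_\epsilon-\lambda)^{-1},\qquad R_j:=(Q_{j,\epsilon}-\lambda)^{-1}.
$$
Operators on $L^2(\Omega)$ are extended by zero to $L^2(M)$.

Consider a family of operators on $L^2$ depending on $\epsilon$ and on $\lambda$ in an open set $\cU\subseteq\C$. We call it \emph{moderate} on $\cU$ if, near each compact subset of $\cU$ and for small $\epsilon$, it is defined, holomorphic in $\lambda$, and of norm $O(\epsilon^{-l})$ for some $l$. We call it \emph{negligible} if the same holds with $O(e^{-c/\epsilon})$ for some $c>0$. Write $\DD_\rho:=\{|\lambda|<\rho\}$, and let $C_0$ be the constant of Lemma~\ref{L:witten} below. This section is devoted to the following result.

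\begin{theorem}\label{T:loc}
Let $\Omega$ be admissible, and let $\chi_j$ be cut-offs for the sets $K_j\subseteq\Omega$ with sufficiently small supports. Let $\rho>C_0$, let $\cN$ be a closed discrete subset of $\DD_\rho$, and suppose that all $R_j$ are moderate on $\cU:=\DD_\rho\setminus\cN$. Then $R$ is moderate on $\cU$.

Moreover, let $D$ be a disc with $\partial D\subseteq\cU$, and let $\Pi_\epsilon$ and $\Pi_{j,\epsilon}$ be the spectral projections of $P_{\epsilon,\Omega}$ and $Q_{j,\epsilon}$ for $D$. Then for every polynomial $g$ and every $a\in C^\infty(M)$ there is $c>0$ with
\begin{equation}\label{E:loc}
\tr\bigl(a\,g(P_{\epsilon,\Omega})\Pi_\epsilon\bigr)=\sum_{K_j\subseteq\Omega}\tr\bigl(a\chi_j^2\,g(Q_{j,\epsilon})\Pi_{j,\epsilon}\bigr)+O(e^{-c/\epsilon}).
\end{equation}
\end{theorem}

\subsection*{The real part of the deformed operator}

\begin{lemma}\label{L:witten}
There is $C_0\geq1$ such that for $0\leq\epsilon\leq1$, $u\in\R$, every smooth real function $h$ and every smooth section $v$,
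\begin{multline}\label{E:witten}
\Re\langle e^{uh}P_\epsilon e^{-uh}v,v\rangle\geq\epsilon\sum\|\bD_iv\|^2\\
+\Bigl\langle\Bigl(1-C_0-uXh-2\epsilon u^2\sum(Y_ih)^2\Bigr)v,v\Bigr\rangle.
\end{multline}
\end{lemma}

\begin{proof}
The conjugation replaces $\bX$ by $\bX-uXh$ and $\bY_i$ by $\bD_i+S_i$, where $S_i:=\bY_i-\bD_i-uY_ih$ is selfadjoint. We have
$$
-\Re\langle(\bD_i+S_i)^2v,v\rangle=\Re\langle(\bD_i+S_i)v,(\bD_i-S_i)v\rangle=\|\bD_iv\|^2-\|S_iv\|^2,
$$
and $\|S_iv\|^2\leq2u^2\|(Y_ih)v\|^2+C\|v\|^2$. The operators $\bX-\bD_0$ and $\bZ$ are bounded.
\end{proof}

We need H\"ormander's estimate with control of its dependence on $\epsilon$, and in a form which survives conjugation.

\begin{lemma}\label{L:sub}
Let $T=\bD_0+S_0-\epsilon\sum(\bD_i+S_i)^2$, where $S_0,\dotsc,S_k$ act on smooth sections. Suppose that $S_0$ and, for $i\geq1$, the operators $S_i$, $S_i^2$ and $[S_i,\bD_i]$ are bounded from $H^\tau$ to $L^2$. Then
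\begin{equation}\label{E:sub}
\|v\|_{2\tau}\leq C\epsilon^{-1}\bigl(\|Tv\|+\|v\|\bigr)
\end{equation}
for smooth $v$ and $0<\epsilon\leq1$. The constant depends on the $S_i$ only through these bounds.
\end{lemma}

\begin{proof}
By the identity
\begin{equation}\label{E:square}
(\bD_i+S_i)^2=\bD_i(\bD_i+2S_i)+[S_i,\bD_i]+S_i^2
\end{equation}
we have $T=\bD_0+S'-\epsilon\sum\bD_i(\bD_i+2S_i)$ with $\|S'v\|\leq C\|v\|_\tau$. It follows that $\Re\langle Tv,v\rangle\geq\frac\epsilon2\sum\|\bD_iv\|^2-C\|v\|_\tau^2$, and so
$$
\|\bD_iv\|\leq C\epsilon^{-1/2}\bigl(\|Tv\|+\|v\|_\tau\bigr),\qquad i\geq1.
$$
Now \eqref{E:hor}, with $w_0=Tv-S'v$ and $w_i=\epsilon(\bD_i+2S_i)v$, gives the same bound for $\|v\|_{2\tau}$. Since $\|v\|_\tau^2\leq\|v\|\|v\|_{2\tau}$, this implies \eqref{E:sub}.
\end{proof}

From now on $T$ denotes an operator $P_{\epsilon,\Omega}+V$, where either $\Omega$ is admissible and $V$ is a non-negative smooth function, or $\Omega=M$ and $V=W_j$. For $\Omega=M$ its domain is $\{v\in L^2\mid Tv\in L^2\}$.

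\begin{lemma}\label{L:basic}
The operator $T$ has compact resolvent and satisfies \eqref{E:sub} on its domain. For $\Re\lambda\leq-C_0$ and $i\geq1$ we have
$$
\|(T-\lambda)^{-1}\|\leq1,\qquad\|\bD_i(T-\lambda)^{-1}\|\leq\epsilon^{-1/2}.
$$
If $\Omega=M$, then the smooth sections form a core, and a distribution $v$ is smooth whenever $(T-\lambda)v$ is smooth for some $\lambda\in\C$.
\end{lemma}

\begin{proof}
If $\Omega\neq M$, then $\|v\|_1\leq C(\|v\|+\sum\|\bD_iv\|)$. The claims follow from \eqref{E:witten} with $u=0$ and the theorems of Lax--Milgram and Rellich.

Let $\Omega=M$, and put $A:=\Lambda^s(1+\eta\Lambda^2)^{-1}$ for $0<\eta\leq1$. The operator $ATA^{-1}$ has the form required in Lemma~\ref{L:sub}, with $S_0$ of order $\tau$ and the other $S_i$ of order $0$, uniformly in $\eta$. If $v$ and $Tv$ lie in $H^s$, we apply that lemma to $Av\in H^2$ and let $\eta\to0$. This shows $v\in H^{s+2\tau}$, and iteration proves the assertion on smoothness. It holds for the formal adjoint too, which is an operator of the same type.

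Let $\Re\lambda\leq-C_0$. By \eqref{E:witten} and smoothness, neither $T-\lambda$ nor its formal adjoint has a kernel in $L^2$. Hence the closure of $T-\lambda$ from the smooth sections, which is bounded below, is onto. It therefore coincides with $T-\lambda$. Now \eqref{E:sub} and \eqref{E:witten} extend to the domain and give the remaining assertions.
\end{proof}

If $h$ commutes with $V$, then \eqref{E:witten} holds for $T$ with the additional term $\langle Vv,v\rangle\geq0$ on the right. By density it holds whenever $e^{-uh}v$ lies in the domain of $T$. We use it first with a fixed parameter $u$, and then with $u$ proportional to $1/\epsilon$.

\begin{lemma}\label{L:outer}
Suppose that $V$ is a function with $V\geq\rho+C_0+2$ on $\cK\cap\Omega$. Then, for small $\epsilon$, the resolvent $(T-\lambda)^{-1}$ is holomorphic and uniformly bounded on $\DD_\rho$.
\end{lemma}

\begin{proof}
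Fix $u$ so large that $V-uXF\geq\rho+C_0+1$ on $\bar\Omega$. As soon as $2\epsilon u^2\sum(Y_iF)^2\leq1$, the real part of $e^{uF}(T-\lambda)e^{-uF}$ is at least $1$.
\end{proof}

\begin{lemma}\label{L:upstream}
Let $f$ be a Lyapunov function and $t_0<t_1$. Let $\psi$ be a smooth function supported in $\{f\geq t_1\}$, and $\psi'$ a bounded function supported in $\{f\leq t_0\}$. If $V=W_j$, assume that $f=F$ and $t_0,t_1\in[c_j-\delta,c_j+\delta]$. Then $\psi(T-\lambda)^{-1}\psi'$ and $\bD_i\psi(T-\lambda)^{-1}\psi'$, $i\geq1$, are negligible for $\Re\lambda<-C_0$.
\end{lemma}

\begin{proof}
Let $h:=\theta\circ f$, where $\theta$ increases from $0$ to $1$ and $\theta'$ has compact support in $(t_0,t_1)\setminus f(\cK)$. Then $h$ commutes with $V$, and $-Xh\geq\kappa\sum(Y_ih)^2$ for some $\kappa>0$. Put $u:=\kappa/2\epsilon$ and $v:=e^{uh}(T-\lambda)^{-1}\psi'w$. Since $e^{uh}\psi'=\psi'$, inequality \eqref{E:witten} gives
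$$
\|v\|^2+\epsilon\sum\|\bD_iv\|^2\leq\|\psi'w\|\|v\|.
$$
On the other hand, $\psi(T-\lambda)^{-1}\psi'w=e^{-u}\psi v$.
\end{proof}

\subsection*{Locality of the resolvent}

An orbit which has left a basic set does not return to it. The next two lemmas express this for the resolvents.

\begin{lemma}\label{L:local}
Let $Z$ be one of the sets $K_j$ or a point outside $\cK$. Every open neighborhood $U$ of $Z$ contains a neighborhood $U'$ with the following property. Suppose that $T=P_{\epsilon,\Omega}+V$ and $T'=P_{\epsilon,\Omega'}+V'$, where $\Omega\cap U=\Omega'\cap U$ and $V,V'$ are functions which agree on $U$. Then, for smooth $\chi,\chi'$ supported in $U'$,
$$
\chi\bigl((T'-\lambda)^{-1}-(T-\lambda)^{-1}\bigr)\chi'
$$
is negligible for $\Re\lambda<-C_0$.
\end{lemma}

\begin{proof}
Choose $\eta\in C_c^\infty(U)$, equal to $1$ near $Z$, with $\supp d\eta\cap\cK=\emptyset$. Choose $b$ equal to $1$ near $\supp d\eta$ and to $0$ near $\cK\cup Z$. Let $\sigma>0$ be so small that $F\pm3\sigma b$ are Lyapunov functions. Put $c:=F(Z)$, and let $U'$ be a neighborhood of $Z$ on which $\eta=1$, $b=0$ and $|F-c|<\sigma$.

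Multiplication by $\eta$ maps the domain of $T'$ into that of $T$. Applying $T-\lambda$ to $\eta(T'-\lambda)^{-1}\chi'$, we see that the operator in question equals
$$
\chi(T-\lambda)^{-1}[P_\epsilon,\eta](T'-\lambda)^{-1}\chi'.
$$
The commutator is a combination of $1,\bD_1,\dotsc,\bD_k$ with bounded coefficients supported in $\supp d\eta$. Write it as $[P_\epsilon,\eta](\psi_++\psi_-)$, where $\psi_\pm$ is smooth and supported in $\{b=1,\ \pm(F-c)\geq-\sigma\}$.

On $\supp\psi_+$ we have $F+3\sigma b\geq c+2\sigma$. Hence $[P_\epsilon,\eta]\psi_+(T'-\lambda)^{-1}\chi'$ is negligible by Lemma~\ref{L:upstream}. On $\supp\psi_-$ we have $F-3\sigma b\leq c-2\sigma$. Hence $\chi(T-\lambda)^{-1}$ is negligible on sections supported there. In both cases the remaining factor is moderate by Lemma~\ref{L:basic}.
\end{proof}

\begin{lemma}\label{L:absorb}
Let $\psi$ and $\psi'$ be smooth, with supports in $\{F>c_j-\delta\}$ and $\{F<c_j+\delta\}$, respectively. Then $\psi(R_M-R_j)\psi'$ is negligible for $\Re\lambda<-C_0$.
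\end{lemma}

\begin{proof}
This operator equals $\sum_\pm\psi R_j\omega_j^\pm\Lambda^\tau\omega_j^\pm R_M\psi'$. By Lemma~\ref{L:upstream} the factors $\psi R_j\omega_j^-$ and $\omega_j^+R_M\psi'$ are negligible. By \eqref{E:sub} the families $\Lambda^{2\tau}\omega_j^\pm R_M\psi'$ are moderate. Interpolation shows that $\Lambda^\tau\omega_j^+R_M\psi'$ is negligible, and so both summands are.
\end{proof}

\subsection*{Comparison with the model operators}

Lemmas~\ref{L:upstream}--\ref{L:absorb} hold only far to the left of the spectrum. The following observation removes this restriction.

\begin{lemma}\label{L:circles}
A family which is moderate on a connected open set $\cU$, and negligible on a non-empty open subset, is negligible on $\cU$.
\end{lemma}

\begin{proof}
Consider three concentric closed discs in $\cU$. By Hadamard's three circles theorem the maxima of the norm on these discs satisfy $M_2\leq M_1^\vartheta M_3^{1-\vartheta}$, where $0<\vartheta<1$ depends only on the radii. If $M_1=O(e^{-c/\epsilon})$ and $M_3=O(\epsilon^{-l})$, then $M_2=O(e^{-\vartheta c/2\epsilon})$. Every point of $\cU$ is reached from the given subset in finitely many such steps.
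\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:loc}]
In this proof $i$ and $j$ label the sets $K_j\subseteq\Omega$. The set $\cU$ is connected, and $\cU_0:=\cU\cap\{\Re\lambda<-C_0\}$ is not empty. We require $\chi_j$ to be supported in the neighborhood $U'$ which Lemma~\ref{L:local} assigns to $Z=K_j$ and $U=\Omega$. By that lemma and Lemma~\ref{L:absorb},
\begin{equation}\label{E:diag}
\chi_j(R-R_j)\chi_j\quad\text{is negligible on $\cU_0$.}
\end{equation}

Put $\nu:=\rho+C_0+2$, $V:=\nu\sum_j\chi_j^2$ and $R_V:=(P_{\epsilon,\Omega}+V-\lambda)^{-1}$. By Lemma~\ref{L:outer} the operator matrix $\cM$ with entries
$$
\cM_{ij}:=\delta_{ij}-\nu\chi_iR_V\chi_j
$$
is holomorphic and uniformly bounded on $\DD_\rho$. On $\cU_0$ we have $R-R_V=R_VVR=RVR_V$. Hence $\cM$ is invertible there, and its inverse has the entries $\delta_{ij}+\nu\chi_iR\chi_j$. In both matrices the entries with $c_i>c_j$ are negligible on $\cU_0$, by Lemma~\ref{L:upstream}. Consequently their diagonal entries are inverse to each other, up to negligible terms. Together with \eqref{E:diag} this shows that
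$$
\cM_{jj}(1+\nu\chi_jR_j\chi_j)-1,\qquad(1+\nu\chi_jR_j\chi_j)\cM_{jj}-1,\qquad\cM_{ij}\quad(c_i>c_j)
$$
are negligible on $\cU_0$. These families do not involve $R$, and they are moderate on $\cU$. By Lemma~\ref{L:circles} they are negligible on $\cU$.

Thus, on $\cU$, the matrix $\cM$ is a negligible perturbation of a triangular matrix whose diagonal entries have moderate inverses. Therefore $\cM^{-1}$ exists and is moderate. The operator
$$
R_V+\nu\sum_{i,j}R_V\chi_i(\cM^{-1})_{ij}\chi_jR_V
$$
is a right inverse of $P_{\epsilon,\Omega}-\lambda$. Since the latter has index zero, this is $R$. So $R$ is moderate on $\cU$, and by Lemma~\ref{L:circles} the family \eqref{E:diag} is negligible on all of $\cU$.

We turn to the traces. Put
$$
\Theta:=g(P_{\epsilon,\Omega})\Pi_\epsilon=-\frac1{2\pi\ii}\int_{\partial D}g(\lambda)R\,d\lambda,
$$
and define $\Theta_j$ in the same way from $R_j$. By \eqref{E:sub} the projections $\Pi_\epsilon$ and $\Pi_{j,\epsilon}$ map $L^2$ to $H^{2\tau}$ with norm $O(\epsilon^{-l})$, for some $l$. Hence $\|v\|_{2\tau}\leq C\epsilon^{-l}\|v\|$ on their ranges, and by Weyl's law for $\Lambda$ their ranks are bounded by a power of $1/\epsilon$. The operator $\chi_j(\Theta-\Theta_j)\chi_j$ has exponentially small norm. By the bound on the ranks, its trace norm is exponentially small as well.

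It remains to estimate $\tr(a(1-\sum_j\chi_j^2)\Theta)$. Let $x\in\bar\Omega\setminus\cK$, and choose a function $V'$ as in Lemma~\ref{L:outer} which vanishes near $x$. If $\psi$ and $\psi'$ are supported close enough to $x$, then $\psi(R-R_{V'})\psi'$ is negligible on $\cU$, by Lemmas~\ref{L:local} and~\ref{L:circles}. Since $R_{V'}$ is holomorphic on $\DD_\rho$, the norm and hence the trace norm of $\psi\Theta\psi'$ are exponentially small. Taking $\psi'=1$ on $\supp\psi$, we get $\tr(a\psi\Theta)=O(e^{-c/\epsilon})$. On $\bar\Omega$ the function $1-\sum_j\chi_j^2$ is a finite sum of such functions $\psi$. This proves \eqref{E:loc}.
\end{proof}

\section{Asymptotics of the model operators and the proof of Theorem~\ref{T:main}}\label{S:model}

We fix one of the sets $K_j$ and write $K$, $c$, $\omega^\pm$, $W$, $Q_\epsilon$ and $R_\epsilon$ for $K_j$, $c_j$, $\omega_j^\pm$, $W_j$, $Q_{j,\epsilon}$ and $R_j$. Let $\chi$ be a cut-off for $K$.

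\begin{theorem}\label{T:model}
Let $\rho>C_0$ and $L\geq1$. There is a closed discrete set $\cN_j\subseteq\DD_\rho$, containing the resonances of $K$ in $\DD_\rho$, such that $R_\epsilon$ is moderate on $\DD_\rho\setminus\cN_j$. If $D$ is a disc with $\partial D\subseteq\DD_\rho\setminus\cN_j$, then
$$
\tr\bigl(a\chi^2g(Q_\epsilon)\Pi_{j,\epsilon}\bigr)=\sum_{l<L}t_l\epsilon^l+O(\epsilon^L)
$$
with suitable constants $t_l$. For $a=g=1$ we have $t_0=\sum_{\lambda\in D}m_j(\lambda)$.
\end{theorem}

The operator $W$ may create eigenvalues which have nothing to do with $K$. This is the reason for the set $\cN_j$ and for the factor $\chi^2$.

\subsection*{An escape function}

Let $p(x,\xi):=\xi(X(x))$. Its Hamiltonian field $H_p$ generates the lift $\Phi_t$ of $\varphi_t$ to $T^*M$, and induces a flow on the cosphere bundle $S^*M$. Consider the compact set
$$
\Sigma:=\{p=0,\ |F-c|\leq2\delta\}\subseteq S^*M.
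$$

\begin{lemma}\label{L:escape}
There are $\mathsf m\in C^\infty(S^*M)$ and a smooth fiber metric, with norm $\varrho$, such that $G:=\mathsf m\log\varrho$ satisfies $H_pG\leq-1$ for all large $\xi$ in a conic neighborhood of $\Sigma$.
\end{lemma}

\begin{proof}
Over $K$ we use the averaging construction of \cite{FRS08}. By hyperbolicity, the annihilator of $X$ over $K$ is the sum of two invariant subbundles, one contracted and one expanded exponentially by $\Phi_t$. Write $\xi=\xi_s+\xi_u$ accordingly. Let $\Sigma_K$ be the part of $\Sigma$ over $K$, and let $\Sigma_s,\Sigma_u\subseteq\Sigma_K$ be the two sphere bundles, which may be empty. Put $\varrho(\xi)^2:=\int_0^{T_0}|\Phi_t\xi|^2dt$. For large $T_0$ the function $\ell:=H_p\log\varrho$ on $S^*M$ is negative on $\Sigma_s$ and positive on $\Sigma_u$.

Choose a forward invariant compact neighborhood $N_u$ of $\Sigma_u$ in $\Sigma_K$ on which $\ell>0$. Likewise choose a backward invariant compact neighborhood $N_s$ of $\Sigma_s$ on which $\ell<0$. Let $e\colon S^*M\to[-1,1]$ be a smooth function with the following properties: it equals $-1$ near $\Sigma_u$ and $1$ near $\Sigma_s$; it is negative on $N_u$ and positive on $N_s$; and $|e|<1$ on the rest of $\Sigma_K$. Put
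$$
\mathsf m_1:=\int_{-T}^Te\circ\Phi_t\,dt,\qquad\text{so that}\qquad H_p\mathsf m_1=e\circ\Phi_T-e\circ\Phi_{-T}.
$$
Take $T$ large and let $z\in\Sigma_K$. If $|\xi_u|\geq|\xi_s|$ at $z$, then $e=-1$ near $\Phi_Tz$. Otherwise $e=1$ near $\Phi_{-T}z$. Hence $H_p\mathsf m_1\leq0$ on an open neighborhood $\mathcal O$ of $\Sigma_K$ in $S^*M$.

Suppose that $H_p\mathsf m_1(z)=0$. Then the values $e(\Phi_{\pm T}z)$ are both $-1$ or both $1$. In the first case the whole orbit segment lies in $N_u$, and in the second it lies in $N_s$. In either case $\mathsf m_1(z)\ell(z)<0$.

The set $\Sigma\setminus\Sigma_K$ lies over $\{XF<0\}$, and its subset $\Sigma\setminus\mathcal O$ is compact. So for a large constant $\kappa$ the function
$$
\mathsf m:=\mathsf m_1+\kappa(F-c)
$$
satisfies $H_p\mathsf m<0$ on $\Sigma\setminus\Sigma_K$ and $H_p\mathsf m\leq0$ on $\mathcal O$. On $\Sigma_K$ we have $\mathsf m=\mathsf m_1$ and $H_p\mathsf m=H_p\mathsf m_1$. Since
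$$
H_pG=(H_p\mathsf m)\log\varrho+\mathsf m\ell,
$$
each point of $\Sigma$ has a conic neighborhood on which $H_pG$ is bounded above by a negative constant for large $\xi$. By compactness a multiple of $\mathsf m$ is as required.
\end{proof}

Modify $G$ near the zero section so that it is smooth. We use the calculus of operators of variable order from \cite[Appendix]{FRS08}. Say that an operator has \emph{order $l+$} if it lies in $\Psi^{l+\eta}_{1-\eta,\eta}$ for every small $\eta>0$. For $N>0$ there is an elliptic operator $A_N$ with scalar principal symbol $e^{NG}$ which is invertible on smooth sections and on distributions. Conjugation by $A_N$ changes a classical operator of order $l$ by an operator of order $(l-1)+$, and
\begin{equation}\label{E:conj}
A_N\bX A_N^{-1}-\bX+N\Op(H_pG)\quad\text{has order $(-1)+$.}
\end{equation}
Let $\cH_s$ be the completion of the smooth sections in the norm $|v|_s:=\|A_Nv\|_s$. Smooth functions act boundedly on $\cH_s$, the operator $\Delta$ maps $\cH_{s+2}$ to $\cH_s$, and $H^l\subseteq\cH_0\subseteq H^{-l}$ for some $l$.

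\subsection*{A lower bound off a finite dimensional subspace}

Conjugation by $A_N$ destroys the semiboundedness of a degenerate $\Delta$. However, the terms responsible for this have order $0+$, so Lemma~\ref{L:sub} controls them at the cost of a small power of $\epsilon$.

\begin{proposition}\label{P:lower}
Let $s_0\in\N$, and let $N$ be sufficiently large. Then there are $\epsilon_0>0$, a constant $C$, and an operator $J$ of finite rank with smooth kernel such that
$$
|v|_s\leq C\,|(Q_\epsilon+J-\lambda)v|_s
$$
for smooth $v$, $0<\epsilon\leq\epsilon_0$, $|\lambda|\leq\rho$ and $s=0,1,\dotsc,s_0$.
\end{proposition}

\begin{proof}
The operators $Z_s:=\Lambda^s\bX\Lambda^{-s}-\bD_0$ are bounded and do not depend on $N$. Fix $N\geq\rho+3+\max_s\|Z_s\|$. For a given $s$ put $A:=\Lambda^sA_N$ and $\tilde Q_\epsilon:=AQ_\epsilon A^{-1}$. Let
$$
B:=\theta\Lambda^{-3/2}\bD_0,
$$
with $\theta>0$ so small that $\|B\|\leq1/2$. This operator has order $-1/2$. We will pair $(\tilde Q_\epsilon-\lambda)v$ with $(1+B)v$.

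Consider first $\epsilon=0$. By \eqref{E:conj} we have $\tilde Q_0=\bD_0+Z_s+W-N\Op(H_pG)$, up to an operator of order $-1/2$. Recall that $\tau\leq1/4$. Hence, up to an operator of order $-1/4$,
$$
(1+B^*)(\tilde Q_0-\lambda)=\bD_0+Z_s-\lambda+\Op(q),
$$
where $q\in S^{1/2}_{1,0}$ is the real scalar symbol given for large $\xi$ by
$$
q=\theta p^2|\xi|^{-3/2}+\bigl((\omega^+)^2+(\omega^-)^2\bigr)|\xi|^\tau-NH_pG.
$$
We have $q\geq N$ for large $\xi$. In a conic neighborhood of $\Sigma$ this follows from Lemma~\ref{L:escape}. Outside it the sum of the first two terms is at least a positive multiple of $|\xi|^\tau$, whereas $H_pG=O(\log|\xi|)$. The sharp G{\aa}rding inequality now gives
$$
\Re\langle(\tilde Q_0-\lambda)v,(1+B)v\rangle\geq3\|v\|^2-C_1\|v\|_{-1/8}^2.
$$
Let $\pi$ be the orthogonal projection onto a finite sum of eigenspaces of $\Lambda$, so large that $C_1\|v\|^2_{-1/8}\leq\|v\|^2+C_1\|\pi v\|^2$. Put $\tilde J:=C_1(1+B^*)^{-1}\pi$. This operator has finite rank and a smooth kernel, and
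\begin{equation}\label{E:first}
\Re\langle(\tilde Q_0+\tilde J-\lambda)v,(1+B)v\rangle\geq2\|v\|^2.
\end{equation}

Next we consider the noise. We have $A\bY_iA^{-1}=\bD_i+S_i$, where $S_i$, $S_i^2$ and $[S_i,\bD_i]$ have order $0+$. The operators $A\bZ A^{-1}$ and $[\bD_i,B]$ are bounded. From \eqref{E:square} we obtain
\begin{align*}
\Re\langle A&\Delta A^{-1}v,(1+B)v\rangle\\
&\geq\sum\Re\bigl\langle(\bD_i+2S_i)v,(1+B)\bD_iv+[\bD_i,B]v\bigr\rangle-C\|v\|_{\tau/2}^2\\
&\geq\sum\bigl(\tfrac12\|\bD_iv\|^2-C\|\bD_iv\|\|v\|_{\tau/2}\bigr)-C\|v\|^2_{\tau/2}\geq-C\|v\|^2_{\tau/2}.
\end{align*}
Put $w:=(\tilde Q_\epsilon+\tilde J-\lambda)v$. Lemma~\ref{L:sub} applies to $\tilde Q_\epsilon$, and therefore
$$
\|v\|_{\tau/2}\leq\|v\|^{3/4}\|v\|_{2\tau}^{1/4}\leq C\epsilon^{-1/4}\bigl(\|w\|+\|v\|\bigr).
$$
Combining these two estimates with \eqref{E:first} yields
$$
\tfrac32\|w\|\|v\|\geq2\|v\|^2-C\epsilon^{1/2}\bigl(\|w\|+\|v\|\bigr)^2.
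$$
For small $\epsilon$ this forces $\|v\|\leq\|w\|$. In other words, $|v|_s\leq|(Q_\epsilon+J_s-\lambda)v|_s$ with $J_s:=A^{-1}\tilde JA$.

Finally take $J:=J_0$. Since $|(J_s-J)v|_s\leq C|v|_0\leq C|(Q_\epsilon+J-\lambda)v|_0$, this operator serves for all $s$.
\end{proof}

\subsection*{The limit of vanishing noise}

Apply Proposition~\ref{P:lower} with $s_0=4L+2$. By Lemma~\ref{L:basic} the operator $Q_\epsilon+J$ has compact resolvent and smooth eigensections. Hence
$$
\Gamma_\epsilon:=(Q_\epsilon+J-\lambda)^{-1},\qquad\lambda\in\DD_\rho,\quad0<\epsilon\leq\epsilon_0,
$$
exists and preserves smoothness. It extends to a uniformly bounded holomorphic family on each of the spaces $\cH_0,\dotsc,\cH_{s_0}$. The identity
$$
\Gamma_\epsilon-\Gamma_{\epsilon'}=(\epsilon'-\epsilon)\Gamma_\epsilon\Delta\Gamma_{\epsilon'}
$$
shows that, as $\epsilon\to0$, it converges strongly on $\cH_0,\dotsc,\cH_{4L}$ to a bounded holomorphic family $\Gamma_0$. The identity persists for $\epsilon'=0$. Iterating it we get, uniformly in $\lambda$,
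\begin{equation}\label{E:taylor}
\Gamma_\epsilon=\sum_{l<L}(-\epsilon)^l\Gamma_0(\Delta\Gamma_0)^l+O(\epsilon^L)\colon\cH_{s+2L}\to\cH_s,\qquad s=0,\dotsc,2L.
\end{equation}

Factor $J=\alpha\beta$, where $\alpha$ maps $\C^r$ to smooth sections and $\beta$ is given by pairing with $r$ smooth sections. Consider the $r\times r$ matrix
$$
\mathsf M_\epsilon(\lambda):=1-\beta\Gamma_\epsilon\alpha,\qquad0\leq\epsilon\leq\epsilon_0.
$$
For $\epsilon>0$ it is invertible if and only if $Q_\epsilon-\lambda$ is, and then
\begin{equation}\label{E:schur}
R_\epsilon=\Gamma_\epsilon+\Gamma_\epsilon\alpha\,\mathsf M_\epsilon^{-1}\beta\Gamma_\epsilon,\qquad\mathsf M_\epsilon^{-1}=1+\beta R_\epsilon\alpha.
\end{equation}
For $\Re\lambda<-C_0$ the second formula and Lemma~\ref{L:basic} bound $\mathsf M_\epsilon^{-1}$ uniformly. So $\det\mathsf M_0$ does not vanish identically. We let $\cN_j$ be its set of zeros, and define $R_0$ by the first formula in \eqref{E:schur}. This is a meromorphic family on $\cH_0$ whose polar parts have finite rank. On compact subsets of $\DD_\rho\setminus\cN_j$ and for small $\epsilon$, the resolvent $R_\epsilon$ exists, is uniformly bounded on $\cH_0$, and converges strongly to $R_0$.

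\begin{lemma}\label{L:moderate}
The family $R_\epsilon$ is moderate on $\DD_\rho\setminus\cN_j$.
\end{lemma}

\begin{proof}
Choose $l\in\N$ with $H^{2\tau l}\subseteq\cH_0\subseteq H^{-2\tau l}$. For $|s|\leq2\tau l$ the operator $\Lambda^sQ_\epsilon\Lambda^{-s}$ has the form in Lemma~\ref{L:sub}, with $S_0-W$ and $S_1,\dotsc,S_k$ of order $0$. By \eqref{E:square} its real part is bounded below, uniformly in $\epsilon$. Hence there is $\mu<-C_0$ such that $R_\epsilon(\mu)$ is uniformly bounded on these spaces $H^s$. By \eqref{E:sub} it maps $H^s$ to $H^{s+2\tau}$ with norm $O(\epsilon^{-1})$. Now use
$$
R_\epsilon(\lambda)=\sum_{i=0}^{2l-1}(\lambda-\mu)^iR_\epsilon(\mu)^{i+1}+(\lambda-\mu)^{2l}R_\epsilon(\mu)^lR_\epsilon(\lambda)R_\epsilon(\mu)^l.
$$
In the last term $R_\epsilon(\lambda)$ is uniformly bounded from $H^{2\tau l}$ to $H^{-2\tau l}$. Thus the right hand side is $O(\epsilon^{-2l})$ on $L^2$.
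\end{proof}

\subsection*{The multiplicities}

For $\lambda_0\in\cN_j$ let $\Pi_0$ be minus the residue of $R_0$ at $\lambda_0$. It has finite rank. Being the strong limit of spectral projections of $Q_\epsilon$, it is a projection on $\cH_0$.

\begin{lemma}\label{L:mult}
The family $\chi R_0\chi$ is a meromorphic continuation of $\chi(\bX-\lambda)^{-1}\chi$ to $\DD_\rho$. Moreover, $\chi\Pi_0\chi$ is a projection whose rank does not depend on $\chi$.
\end{lemma}

\begin{proof}
Let $\Re\lambda<-C_0$. For smooth $v$ we have $R_M(\bX-\lambda)v=v-\epsilon R_M\Delta v$. The smooth sections are invariant under $e^{-t\bX}$ and hence form a core for $\bX$. So $R_M$ converges strongly on $L^2$ to $(\bX-\lambda)^{-1}$. From Lemma~\ref{L:absorb} we conclude that
\begin{equation}\label{E:flow}
\psi R_0\psi'=\int_0^\infty e^{t\lambda}\psi e^{-t\bX}\psi'\,dt
\end{equation}
on smooth sections, whenever $\supp\psi\subseteq\{F>c-\delta\}$ and $\supp\psi'\subseteq\{F<c+\delta\}$. This proves the first assertion.

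Consider the open sets
\begin{align*}
O_1&:=\{x\mid F(x)>c-\delta\text{ and }F(\varphi_{-t}x)>c+\delta\text{ for some }t\geq0\},\\
O_2&:=\{x\mid F(x)<c+\delta\text{ and }F(\varphi_tx)<c-\delta\text{ for some }t\geq0\}.
\end{align*}
They cover $M\setminus K$. Indeed, suppose that $F(x)\geq c$ and $x\notin O_1$. On the $\alpha$-limit set of $x$ the function $F$ is constant, with a value in $[c,c+\delta]$. So this set lies in $K$. Hence $F=c$ along the backward orbit of $x$, and $x\in K$. The case $F(x)\leq c$ is symmetric.

Write $1-\chi^2=\psi_1+\psi_2$, where $\psi_1$ and $\psi_2$ have compact supports in $O_1$ and $O_2$. The operator $e^{-t\bX}$ moves supports by $\varphi_t$. Therefore $\psi_1e^{-t\bX}\chi$ and $\chi e^{-t\bX}\psi_2$ vanish for large $t$. By \eqref{E:flow} the families $\psi_1R_0\chi$ and $\chi R_0\psi_2$ have no poles, whence $\psi_1\Pi_0\chi=0=\chi\Pi_0\psi_2$. It follows that
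$$
(\chi\Pi_0\chi)^2=\chi\Pi_0(1-\psi_1-\psi_2)\Pi_0\chi=\chi\Pi_0\chi.
$$
The cut-offs form a convex set, and rank is constant along a continuous path of projections.
\end{proof}

As $\rho$ is arbitrary, Lemma~\ref{L:mult} contains Theorem~\ref{T:DG}. It also shows that $\tr(\chi\Pi_0\chi)=m_j(\lambda_0)$, and that $m_j$ vanishes on $\DD_\rho\setminus\cN_j$.

\begin{proof}[Proof of Theorem~\ref{T:model}]
In view of Lemma~\ref{L:moderate} only the traces are left. Since $\Gamma_\epsilon$ is holomorphic on $\DD_\rho$, formula \eqref{E:schur} gives
$$
\tr\bigl(a\chi^2g(Q_\epsilon)\Pi_{j,\epsilon}\bigr)=-\frac1{2\pi\ii}\int_{\partial D}g(\lambda)\tr_{\C^r}\bigl(\mathsf M_\epsilon^{-1}\,\beta\Gamma_\epsilon a\chi^2\Gamma_\epsilon\alpha\bigr)\,d\lambda.
$$
By \eqref{E:taylor}, used with $s=2L$ and with $s=0$, the integrand is a polynomial in $\epsilon$ up to $O(\epsilon^L)$. For $\epsilon=0$ and $a=g=1$ the right hand side is the sum of the traces $\tr(\chi\Pi_0\chi)$ over the points of $\cN_j\cap D$. This sum equals $\sum_{\lambda\in D}m_j(\lambda)$.
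\end{proof}

\subsection*{Proof of Theorem~\ref{T:main}}

Fix $L\geq1$, and $\rho>C_0$ with $\bar D\subseteq\DD_\rho$. By Theorem~\ref{T:model} the hypothesis of Theorem~\ref{T:loc} holds with $\cN:=\bigcup\cN_j$. Surround the finitely many points of $\cN\cap\bar D$ by small disjoint open discs whose closures contain no further point of $\cN$, and which lie in $D$ if their centers do. Since $R$ is moderate on $\DD_\rho\setminus\cN$, for small $\epsilon$ all eigenvalues in $\bar D$ belong to these discs.

The number of eigenvalues in the disc around $\lambda_0$ is the trace of the corresponding spectral projection. By \eqref{E:loc} and Theorem~\ref{T:model} this integer tends to $m(\lambda_0)$, so it equals $m(\lambda_0)$ for small $\epsilon$. In particular, the discs centered on $\partial D$ contain no eigenvalue. This proves (i).

Summing \eqref{E:loc} over the discs in $D$ gives the expansion in (ii) up to $O(\epsilon^L)$, and $L$ was arbitrary.

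For (iii) we use the same cut-offs for $\Omega$ and $\Omega'$. By \eqref{E:loc} the power sums of the two sets of eigenvalues differ by exponentially small terms. Both sets have the same fixed cardinality, so by Newton's identities the same is true for the coefficients of the monic polynomials having these roots. The roots depend H\"older continuously on the coefficients, and (iii) follows.\qed

\subsection*{Proof of the corollaries}

On forms we have $P_\epsilon=d\kappa_\epsilon+\kappa_\epsilon d$ with $\kappa_\epsilon:=\iota_X+\epsilon d^*$. Thus every spectral projection commutes with $d$, and $P_\epsilon$ is null-homotopic on its image and on its kernel. Whichever of these two subcomplexes does not belong to the eigenvalue $0$ is therefore acyclic. Corollary~\ref{C:morse} follows by applying Theorem~\ref{T:main} to a small disc around $0$.

For Corollary~\ref{C:dynamo}, let $\zeta_q$ be the series \eqref{E:orbits} of the given basic set for $q$-forms. Then
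$$
\sum_q(-1)^qq\tr\textstyle\bigwedge^q(1\oplus\mathcal P_\gamma)=-\det(1-\mathcal P_\gamma).
$$
This number is positive, because the stable line bundle is orientable. Hence $\sum_q(-1)^qq\,\zeta_q=\sum_\gamma T_\gamma^\sharp e^{\lambda T_\gamma}$. The number of closed orbits grows at the exponential rate $h$, see \cite{B72}, so by Landau's theorem this series is singular at $-h$. By Remark~\ref{R:orbits}, $-h$ is a resonance in some degree.

By Theorem~\ref{T:main} the spectral subcomplex of an arbitrarily small disc around $-h$ is non-zero for small $\epsilon$, and we have seen that it is acyclic. By the maximum principle, $\pm X+\epsilon\Delta$ has no eigenvalue with negative real part on functions. On $3$-forms $P_\epsilon$ is the transpose of $-X+\epsilon\Delta$. So the subcomplex vanishes in degrees $0$ and $3$. Its part of degree $2$ is therefore non-zero and exact, and we take for $B_\epsilon$ an eigenform in it.\qed

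\section{Appendix; Remarks on flows with cycles}

The resonances of a basic set can be defined whether or not there are cycles, by using only orbit segments which stay in a small neighborhood of it \cite{DG16}. The following example shows that they may then fail to describe the limit of the spectrum. The mechanism is familiar from noisy heteroclinic networks \cite{B11}: noise can carry an orbit around a cycle which no deterministic orbit follows twice.

\begin{proposition}\label{P:cycle}
There are an Axiom A vector field $X$, a Riemannian metric and a function $V\geq0$ on $S^2$ with the following properties. All resonances of $\bX:=X+V$ have real part at least $1$, but the principal eigenvalue $\lambda_\epsilon$ of $\bX+\epsilon\Delta$, with $\Delta$ the Laplacian on functions, satisfies $0\leq\lambda_\epsilon\leq C/\log(1/\epsilon)$ for small $\epsilon$.
\end{proposition}

\begin{proof}
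Take two saddles of the drift $-X$, joined by one orbit in each direction. These orbits form a Jordan curve. Let the two remaining separatrices of one saddle lie on one side of the curve, and those of the other saddle on the other side. On each side place a source and a sink as end points of these separatrices, and let all other orbits on that side run from the source to the sink. The non-wandering set then consists of the six zeros.

We arrange that each saddle has a chart $[-1,1]^2$ in which the metric is Euclidean, $-X=x\partial_x-y\partial_y$, and the cycle leaves along the positive $x$-axis. Let $V=1$ near the sources and sinks, and $V=0$ on a neighborhood $\Omega$ of the cycle which contains both charts. The local correlations at each of the six zeros are $O(e^{-t})$. At the saddles this is because the set of points staying in the chart for time $t$ has area $O(e^{-t})$. So there is no resonance with $\Re\lambda<1$.

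Consider the diffusion generated by $-X-\epsilon\Delta$. Start it in the box $|x|\leq C_1\sqrt\epsilon$, $|y|\leq1/2$ of one chart, and put $T:=\frac12\log(1/\epsilon)$. As long as it stays in the chart,
\begin{gather*}
x_t=e^{t-T}z_t,\qquad z_t:=\frac{x_0}{\sqrt\epsilon}+\sqrt2\int_0^te^{-s}dw_s,\\
y_t=e^{-t}y_0+\sqrt{2\epsilon}\int_0^te^{s-t}dw'_s,
\end{gather*}
with independent Brownian motions $w$ and $w'$. The process $z_t$ is a Brownian motion started in $[-C_1,C_1]$ and run with the clock $1-e^{-2t}$. With probability at least $p_0=p_0(C_1)>0$ it satisfies $|z_t|\leq C_1+1$ for $t\leq1$ and $1/4\leq z_t\leq1/2$ for all $t\geq1$. Independently, with probability at least $1/2$ for small $\epsilon$, we have $|y_t|<1$ on $[0,T]$ and $|y_T|\leq3\sqrt\epsilon$. On these events the diffusion stays in the chart up to time $T$, and it is then within $3\sqrt\epsilon$ of the segment $[1/4,1/2]\times\{0\}$.

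In a fixed time $T_1$ the drift carries this segment into $\{0\}\times[-1/4,1/4]$ in the other chart. During this time the diffusion stays within $C_2\sqrt\epsilon$ of a flow line on the cycle with probability at least $1/2$, by Gronwall's and Chebyshev's inequalities. The constant $C_2$ does not depend on $C_1$, so we may take $C_1=C_2$. Thus the diffusion passes from either box to the other in time $T+T_1$, without leaving $\Omega$, with probability at least $p_0/4$.

By the Markov property and the Feynman--Kac formula, $e^{-t(\bX+\epsilon\Delta)}1\geq(p_0/4)^l$ on the boxes for $t=l(T+T_1)$ and all $l\in\N$. Comparison with the positive principal eigenfunction bounds the left hand side by $C_\epsilon e^{-\lambda_\epsilon t}$. Hence $\lambda_\epsilon\leq\log(4/p_0)/(T+T_1)$. Finally, $\lambda_\epsilon\geq0$ since $V\geq0$.
\end{proof}

\end{document}
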